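\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\newtheorem{maincor}{Corollary}
\renewcommand{\themaincor}{\Roman{maincor}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Fdiv}{Fdiv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hl}{H}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\arr}{\longrightarrow}
\newcommand{\et}{\textup{\'et}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pr}{\mathrm{pr}}
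\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathfrak p}

\begin{document}

\title{$F$-divided sheaves on smooth loci satisfy the Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Hamm--L\^e and Goresky--MacPherson, a smooth complex quasi-projective variety of dimension at least three has the same fundamental group as a general hyperplane section. In characteristic $p>0$ this is false because of wild ramification. We prove that it becomes true again, for hypersurfaces of large degree, when the boundary has codimension at least two. This is the case for the smooth locus of a normal projective variety over a perfect field. The result holds for the whole \'etale fundamental group and for the category of all $F$-divided sheaves. It requires no tameness, no restriction on the singularities and no resolution, and the bound on the degree is explicit. For the \'etale fundamental group we also treat the generic hyperplane.
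\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension at least three over an algebraically closed field, and let $H$ be a hypersurface meeting $X$ transversally. Grothendieck proved in \cite{SGA2} that $X\cap H$ and $X$ have the same \'etale fundamental group. In positive characteristic, representations of this group are special instances of $F$-divided sheaves, which play the role of complex local systems, and Gieseker extended Grothendieck's theorem to them in \cite{Gie}.

Over the complex numbers properness is not needed. If $U\subseteq \PP^n$ is smooth, connected, locally closed and of dimension at least three, then $\pi_1(U\cap H)\simeq\pi_1(U)$ for a general $H$ (see \cite{HL} and \cite{GM}). The proofs use Morse theory, and the statement breaks down in characteristic $p$. The Artin--Schreier cover $z^p-z=y_1$ of $\A^n$ is connected, but it splits over the hyperplane $y_1=0$. The known substitutes therefore restrict the covers. Esnault and Kindler \cite{EK} consider tame covers, and Kerz and Saito \cite{KS} consider abelian covers with bounded ramification. Both assume that $U$ has a smooth compactification with normal crossings boundary.

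There is one basic class of open varieties for which one can hope to keep all covers: the smooth loci $U$ of normal projective varieties $X$. The group $\pi_1^\et(U)$ classifies the covers of $X$ which are \'etale in codimension one, and these are the covers used in the study of singular varieties (see for instance \cite{BCGST}). On the Tannakian side, Tonini and Zhang showed that $\Fdiv(U/k)$ contains $\Fdiv(X/k)$ as a Tannakian subcategory, and that its essentially finite objects recover the \'etale fundamental group (\cite{TZ1}, \cite[Theorems 1.13 and 3.1]{TZ2}). Esnault and Srinivas, with a contribution by Bost, proved the surjectivity half of the Lefschetz theorem for $F$-divided sheaves on such a $U$ (see \cite{ES}).

The other half asks whether every object on $U\cap H$ extends to $U$. When $X$ has dimension three and is singular along a curve, $X\cap H$ has singular points, and covers of $U\cap H$ can be wildly ramified over them. Grothendieck's method meets infinite dimensional obstruction spaces at these points. To our knowledge the question has remained open, even for finite \'etale covers.

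In this paper we answer it. In what follows $k$ is any field of characteristic $p>0$. For a variety $X\subseteq\PP^n_k$ we denote by $J_X\subseteq\sO_X$ its Jacobian ideal. We call a hypersurface \emph{transversal} to $X$ if it is transversal to all limits of tangent spaces of $X$ and contains none of finitely many subvarieties determined by $J_X$ (see \ref{transversal}). In every degree this is a dense open condition. The main result is the following.

\begin{mainthm}\label{thmI}
Let $X\subseteq \PP^n_k$ be a projective variety of dimension at least three which is smooth in codimension one, and let $U$ be its smooth locus. Let $e\geq 0$ be an integer such that $J_X(e)$ is globally generated. If $H$ is a hypersurface of degree $d>3e$ transversal to $X$, then the restriction functor
\[
\Fdiv(U/k)\arr\Fdiv((U\cap H)/k)
\]
is an equivalence.
\end{mainthm}

If $X$ has codimension $h$ and is cut out by equations of degree at most $a$, one can take $e=h(a-1)$. If $X$ is smooth one can take $e=0$, and we recover the theorems of Grothendieck and Gieseker. The bound involves only $X$, so a single hypersurface works for sheaves of all ranks and for covers of all degrees. The theorem applies in particular over $\overline\F_p$.

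\begin{maincor}\label{corI}
In the situation of Theorem \ref{thmI}, the inclusion $U\cap H\subseteq U$ induces an isomorphism of $F$-divided fundamental gerbes, of \'etale Nori fundamental gerbes and of \'etale fundamental groups. In particular every finite \'etale cover of $U\cap H$, however wild, extends uniquely to $U$.
\end{maincor}

Cutting repeatedly, one reduces the study of these groups to dimension two.

\begin{maincor}\label{corII}
Let $X$ and $U$ be as in Theorem \ref{thmI} and assume that $k$ is infinite. Then there is a projective surface $S\subseteq X$ such that $S\cap U$ is smooth, $S\setminus U$ is finite, and
\[
\Fdiv(U/k)\simeq\Fdiv((S\cap U)/k),\qquad \pi_1^\et(S\cap U)\simeq\pi_1^\et(U).
\]
\end{maincor}

For finite covers the condition on the degree can be removed, at the price of taking the generic section.

\begin{mainthm}\label{thmII}
Let $X$ and $U$ be as in Theorem \ref{thmI}, let $K$ be an algebraic closure of $k(a_0,\dots,a_n)$ and let $H\subseteq\PP^n_K$ be the hyperplane $\sum_i a_ix_i=0$. Then $\pi_1^\et(U_K\cap H)\arr\pi_1^\et(U_K)$ is an isomorphism.
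\end{mainthm}

Two questions are not settled here. We do not know whether Theorem \ref{thmI} holds for $d\leq 3e$. We also prove nothing about torsors under non-reduced finite group schemes, that is, about the full Nori fundamental gerbe.

Let us describe the proof of Theorem \ref{thmI}. An $F$-divided sheaf on $V=U\cap H$ extends to the formal neighbourhood of $V$ in $U$. The problem is to control this extension near the singular locus. We observe that a differential operator which is regular on $V$ preserves the sections of the sheaf, and that these sections form a finitely generated module because the boundary has codimension two. It follows that the Taylor expansions of \emph{all} $F$-divided sheaves converge on one and the same region, whose size is measured by $J_X$. We blow up $X$ so that the formal neighbourhood of the strict transform of $X\cap H$ lies in this region. The formal sheaf then extends coherently over the whole strict transform, which is projective. The blow-up lowers the normal bundle by an amount independent of $d$. For $d>3e$ the normal bundle is still ample, and an algebraization theorem of Mich\`ele Raynaud applies.

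The passage through the formal neighbourhood is Grothendieck's. Lemma \ref{taylor} is a form of Tougeron's implicit function theorem \cite{Tou}. The idea of measuring wild ramification by the size of a tubular neighbourhood is due to Abbes and Saito \cite{AS}, and the idea of compensating for it by the degree of the hypersurface appears in \cite{KS}.

The first section collects the facts we need on $F$-divided sheaves and on algebraization. The second contains the uniform estimate on Taylor expansions. Theorem \ref{thmI} and its corollaries are proved in the third section, and Theorem \ref{thmII} in the fourth. Two appendices deal with transversal hypersurfaces and with formal sections.

\section*{Notation}

Throughout, $k$ is a field of characteristic $p>0$. A variety is a geometrically integral separated scheme of finite type over $k$. It is smooth in codimension one if its non-smooth locus has codimension at least two. For a $k$-scheme $X$ we write $X^{(i)}$ for its base change along the $i$-th power of the Frobenius of $k$, and $\phi\colon X^{(i)}\arr X^{(i+1)}$ for the relative Frobenius. If $X$ is a variety of dimension $m$, its Jacobian ideal is $J_X=\Fitt_m(\Omega_{X/k})$. Its zero set is the non-smooth locus of $X$. A hypersurface and its homogeneous equation are denoted by $H$ and $\delta$, and on a standard affine chart we use the letter $\delta$ also for the dehomogenized equation. Base points of fundamental groups are omitted.

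\section{Preliminaries}

We begin with $F$-divided sheaves, following the conventions of \cite{TZ2}.

\begin{defn}
An \emph{$F$-divided sheaf} on a $k$-scheme $X$ is a sequence $E=(E_i,\sigma_i)_{i\in\N}$ of vector bundles $E_i$ on $X^{(i)}$ and isomorphisms $\sigma_i\colon\phi^*E_{i+1}\arr E_i$. These objects, with the compatible sequences of maps, form the category $\Fdiv(X/k)$.
\end{defn}

\begin{thm}[{\cite{TZ1}, see \cite[Remark 1.3, Theorem 1.13, Remark 1.14]{TZ2}}]\label{TZ}
Restriction along a nilpotent closed immersion is an equivalence on $F$-divided sheaves. If $X$ is geometrically connected and of finite type over $k$, then $\Fdiv(X/k)$ is $k$-Tannakian, and its essentially finite objects are the representations of the \'etale Nori fundamental gerbe of $X$.
\end{thm}

The gerbe of the Tannakian category $\Fdiv(X/k)$ is the $F$-divided fundamental gerbe of $X$.

\begin{rmk}\label{crystal}
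Let $E\in\Fdiv(V/k)$, and let $a,b\colon W\arr V$ be $k$-morphisms which agree modulo a nilpotent ideal. For $i$ large their compositions with $V\arr V^{(i)}$ coincide. We thus obtain a canonical isomorphism
\[
\epsilon_{a,b}\colon a^*E_0\arr b^*E_0,
\]
compatible with pullback in $W$.

Suppose that $V$ is closed in a variety $U$, and let $\widehat U$ be the completion of $U$ along $V$. By \ref{TZ}, $E$ extends uniquely to a system $(\widehat E_i,\widehat\sigma_i)$, where $\widehat E_i$ is a vector bundle on the completion of $U^{(i)}$ along $V^{(i)}$. Morphisms extend uniquely as well. If $\rho$ is a $k$-linear retraction onto $V$, defined on an open subset of $\widehat U$, then uniqueness gives an identification $\rho^*E_0=\widehat E_0$ on this subset. For two retractions $\rho,\rho'$, the resulting isomorphism $\rho'^*E_0\simeq\rho^*E_0$ is $\epsilon_{\rho',\rho}$ on every infinitesimal neighbourhood of $V$.
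\end{rmk}

The next lemma is well known (see \cite[Lemma 6]{dS}).

\begin{lem}\label{locally free}
Let $U$ be a smooth variety.
\begin{enumerate}
\item If $\sE_i$ are coherent sheaves on $U^{(i)}$ with $\phi^*\sE_{i+1}\simeq\sE_i$ for all $i$, then they are locally free.
\item If $U'\subseteq U$ is open with complement of codimension at least two, then the restriction $\Fdiv(U/k)\arr\Fdiv(U'/k)$ is an equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) we may assume that $k$ is algebraically closed. Fitting ideals commute with pullback. Hence a Fitting ideal of $\sE_i$ which is contained in a maximal ideal is contained in all its powers, and so it is zero. Thus every Fitting ideal is $0$ or the unit ideal, which proves (1). For (2), extend every $E_i$ to a reflexive sheaf. Since $\phi$ is flat it preserves reflexivity, so the $\sigma_i$ and all morphisms extend uniquely. Now apply (1).
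\end{proof}

We now specify the hypersurfaces that we use.

\begin{defn}\label{transversal}
Let $X\subseteq\PP^n_k$ be a projective variety of dimension $m$ with smooth locus $U$. Consider the closure of $\{(u,T_uU)\mid u\in U\}$ in the Grassmann bundle of $m$-planes of the tangent bundle of $\PP^n$. If $(x,T)$ is a geometric point of this closure, we call $T$ a \emph{limit tangent space} at $x$. A hypersurface $H=\{\delta=0\}$ is \emph{transversal} to $X$ if the following conditions hold over $\overline k$:
\begin{enumerate}
\item[(a)] for every $x\in X\cap H$ and every limit tangent space $T$ at $x$, the form $d\delta$ is non-zero on $T$;
\item[(b)] no irreducible component of the exceptional divisor of the blow-up of $J_X$ is mapped into $H$.
\end{enumerate}
\end{defn}

These conditions are stable under extension of the ground field, and in particular under Frobenius twist. The following two statements are proved in the appendices.

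\begin{lem}\label{bertini}
Let $X\subseteq\PP^n_k$ be a projective variety of dimension $m\geq 2$, smooth in codimension one, with smooth locus $U$. In every degree $d\geq1$ the transversal hypersurfaces form a dense open subset of the space of all hypersurfaces. Let $H$ be one of them, and set $S=(X\cap H)_\red$ and $V=U\cap H$. Then $V$ is smooth, $S$ is a variety, $S\setminus V$ has codimension at least two in $S$, and every prime divisor of $U$ meets $V$.
\end{lem}

\begin{prop}\label{lef}
In the situation of \ref{bertini}, let $\widehat U$ be the completion of $U$ along $V$. For every reflexive coherent sheaf $\sE$ on $U$ the map $\Hl^0(U,\sE)\arr\Hl^0(\widehat U,\widehat\sE)$ is bijective. Consequently completion is fully faithful on reflexive coherent sheaves.
\end{prop}

\begin{rmk}\label{finite}
In the same situation, let $j\colon V\arr S$ be the inclusion and let $E_0$ be a vector bundle on $V$. Then $j_*E_0$ is coherent. Indeed $E_0$ embeds into a finite sum of sheaves $\sO_V(a)$, and $j_*\sO_V$ is the structure sheaf of the normalization of $S$, because $S\setminus V$ has codimension at least two.
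\end{rmk}

Our existence statements rest on the following theorem, which goes back to \cite{Ray}.

\begin{thm}[{\cite[Section 0EL1, Tag 0EL7]{SP}}]\label{raynaud}
Let $Y$ be a proper scheme over a field, $Z\subseteq Y$ the zero scheme of a section of an ample line bundle, and $\sF$ a coherent sheaf on the completion $\widehat Y$ of $Y$ along $Z$. Assume that for all $y\in Z$ and all primes $\pp\subseteq\widehat\sO_{Y,y}$ not containing the ideal of $Z$ one has
\[
\depth\big((\widehat\sF_y)_\pp\big)+\dim(\widehat\sO_{Y,y}/\pp)+\dim\overline{\{y\}}>2 .
\]
Then $\sF$ is the completion of a coherent sheaf on $Y$.
\end{thm}

\begin{lem}\label{algebraize}
In the situation of \ref{bertini}, assume $m\geq 3$. Let $Y$ be a normal integral projective $k$-scheme and $Z\subseteq Y$ an ample effective Cartier divisor. Suppose that an open neighbourhood $W$ of $V$ in $U$ is identified with an open subset of $Y$ in such a way that $Z\cap W=V$. If a vector bundle $\widehat E$ on $\widehat U$ extends to a coherent sheaf on $\widehat Y$, then it is the completion of a reflexive coherent sheaf on $U$.
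\end{lem}
\begin{proof}
Let $\sF$ be the double dual of a coherent extension. The rings $\widehat\sO_{Y,y}$ are normal domains and the modules $\widehat\sF_y$ are reflexive. Let $\pp$ be as in \ref{raynaud} and let $s$ be its height. Since $\pp$ is not maximal we have $s\leq m-1$. The sum in \ref{raynaud} is therefore at least
\[
\min(2,s)+m-s\geq3 .
\]
So $\sF$ is the completion of a coherent sheaf on $Y$. Restrict this sheaf to $W$, extend it coherently to $U$ and take the double dual. The result has completion $\widehat E$.
\end{proof}

\section{Taylor expansions near the singular locus}

The aim of this section is to bound the denominators in the Taylor expansion of a section of an $F$-divided sheaf, independently of the sheaf. We start with functions.

\begin{lem}\label{taylor}
Let $R=k[y_1,\dots,y_n]/I$ be a domain of dimension $r$. Let $f_1,\dots,f_{n-r}\in I$ and assume that
\[
c=\det(\partial f_i/\partial y_j)_{1\leq i\leq n-r,\ r<j\leq n}
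\]
is non-zero in $R$. Then $R[1/c]$ is \'etale over $k[y_1,\dots,y_r]$, and there is a map of $k$-algebras $T\colon R\arr R[[w_1,\dots,w_r]]$ such that
\[
T(y_i)=y_i+c^2w_i\ \text{ for } i\leq r,\qquad T(g)\equiv g \bmod (cw_1,\dots,cw_r)\ \text{ for all } g\in R .
\]
\end{lem}
\begin{proof}
The ring $C=k[y_1,\dots,y_n][1/c]/(f_1,\dots,f_{n-r})$ is \'etale over $k[y_1,\dots,y_r]$. Its quotient $R[1/c]$ is a domain of the same dimension, hence a direct factor. This proves the first claim.

Write $y=(y',y'')$, where $y'$ consists of the first $r$ variables. Let $Q$ be the matrix whose determinant is $c$ and let $Q^*$ be its adjugate. For new variables $\eta=(\eta_{r+1},\dots,\eta_n)$ we have, over $R$,
\[
f(y'+c^2w,\ y''+c\eta)=c\,Q\eta+c^2G(w,\eta),
\]
where $G$ is a vector with entries in the ideal $(w)+(\eta)^2$ of $R[w,\eta]$. Multiplying by $Q^*$ gives $c^2(\eta+Q^*G(w,\eta))$. By successive approximation, the equation $\eta=-Q^*G(w,\eta)$ has a solution with entries in $(w)R[[w]]$. For this solution $f(y'+c^2w,y''+c\eta)=0$, because $R$ is a domain and $c\neq0$.

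The map $k[y]\arr R[[w]]\subseteq R[1/c][[w]]$ given by $y\mapsto(y'+c^2w,y''+c\eta)$ thus extends to a map $C\arr R[1/c][[w]]$. Modulo $(w)$ this is the projection onto the factor $R[1/c]$. Hence it kills the complementary idempotent, and therefore it kills $I$. The induced map is $T$.
\end{proof}

\begin{prop}\label{taylor sheaf}
In the situation of \ref{taylor}, let $V\subseteq\Spec R$ be open, let $E\in\Fdiv(V/k)$, and assume that $M=\Hl^0(V,E_0)$ is generated over $R$ by finitely many elements $\mu_1,\dots,\mu_l$. For $s\geq1$ set $V_s=V\times_k\Spec k[w]/(w)^s$. Then $T$ induces morphisms $T\colon V_s\arr V$ which agree with the projection $\pr\colon V_s\arr V$ modulo $(w)$. Moreover, for every $\mu\in M$ there are $g_1,\dots,g_l\in R[[w]]$ such that
\[
\epsilon_{T,\pr}(T^*\mu)=\sum_j g_j\,\pr^*\mu_j\qquad\text{on } V_s,\ \text{ for all } s .
\]
\end{prop}
\begin{proof}
The morphism $\Spec R[w]/(w)^s\arr\Spec R$ defined by $T$ agrees with the projection modulo $(w)$. In particular the preimage of $V$ is $V_s$. Thus $\epsilon_{T,\pr}(T^*\mu)$ is defined on the whole of $V_s$, and not only where $c$ is invertible. It is an element of
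\[
\Hl^0(V_s,\pr^*E_0)=M\otimes_k k[w]/(w)^s .
\]
These elements are compatible as $s$ varies, so they define an element of $M[[w]]$. This $R[[w]]$-module is generated by $\mu_1,\dots,\mu_l$.
\end{proof}

\begin{rmk}
In terms of the divided derivatives with respect to $y_1,\dots,y_r$, the proposition says that $c^{2|\alpha|}\partial^{[\alpha]}$ preserves the lattice $M$ for every multi-index $\alpha$. The exponent depends neither on $E$ nor on its rank. The hypothesis that $M$ is finitely generated fails when $E\neq0$ and the complement of $V$ contains a divisor. This is where smooth loci differ from arbitrary open varieties.
\end{rmk}

\section{Hypersurfaces of large degree}

In this section we prove Theorem \ref{thmI} and Corollaries \ref{corI} and \ref{corII}. We fix $X$, $U$, $e$ and $H=\{\delta=0\}$ as in Theorem \ref{thmI}, and we set
\[
m=\dim X,\qquad h=n-m,\qquad J=J_X,\qquad S=(X\cap H)_\red,\qquad V=U\cap H .
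\]
We write $\widehat U$ for the completion of $U$ along $V$. The heart of the matter is the following statement.

\begin{thm}\label{key}
Let $E\in\Fdiv(V/k)$. Then the vector bundle $\widehat E_0$ on $\widehat U$ is the completion of a reflexive coherent sheaf on $U$.
\end{thm}

We first explain why it implies Theorem \ref{thmI}.

\begin{proof}[Proof of Theorem \ref{thmI}, assuming Theorem \ref{key}]
The pairs $(X^{(i)},H^{(i)})$ satisfy the same hypotheses as $(X,H)$, so \ref{lef} and \ref{key} apply to all of them.

Given two objects of $\Fdiv(U/k)$, a morphism between their restrictions to $V$ extends uniquely to the completions by \ref{crystal}. By \ref{lef} it extends uniquely to $U$. Hence the functor is fully faithful.

Let $E\in\Fdiv(V/k)$. Applying \ref{key} to the $F$-divided sheaf $(E_{i+j})_{j\in\N}$ on $V^{(i)}$, we find a reflexive sheaf $\sE_i$ on $U^{(i)}$ with completion $\widehat E_i$. Since $\phi$ is flat, $\phi^*\sE_{i+1}$ is reflexive. By \ref{lef}, $\widehat\sigma_i$ comes from an isomorphism $\phi^*\sE_{i+1}\arr\sE_i$. By \ref{locally free} the $\sE_i$ are locally free. They form an $F$-divided sheaf on $U$ which restricts to $E$.
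\end{proof}

To prove \ref{key} we will apply \ref{algebraize} to a suitable birational model of $X$.

\begin{lem}\label{model}
There exist a normal integral projective $k$-scheme $Y$, an ample effective Cartier divisor $Z\subseteq Y$, and a birational morphism $\pi\colon Y^\circ\arr X$ from an open neighbourhood $Y^\circ$ of $Z$, with the following properties.
\begin{enumerate}
\item The ideal $J\sO_{Y^\circ}$ is invertible. If $c$ is a local generator, then $\delta'=\delta/c^3$ is a local equation of $Z$.
\item The map $\pi^{-1}(U)\arr U$ is an open immersion, and it identifies $Z\cap\pi^{-1}(U)$ with $V$.
\item The scheme $Z$ is integral.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X_1$ be the normalization of the blow-up of $J$, and write $J\sO_{X_1}=\sO(-D)$. The line bundles $\sO(1)$ and $\sO(e)(-D)$ are globally generated, and together they define a finite map from $X_1$ to a product of two projective spaces. Since $d>3e$, the line bundle
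\[
\sO(d)(-3D)=\sO(d-3e)\otimes\big(\sO(e)(-D)\big)^{\otimes3}
\]
is ample on $X_1$.

Let $S_1\subseteq X_1$ be the divisor of $\delta$. By \ref{transversal}(b) it has no component in common with $D$. Since $X_1$ is normal, $\delta$ and $c^3$ form a regular sequence along $S_1\cap D$, where $c$ is a local equation of $D$. The blow-up of $X_1$ along the ideal $(\delta,c^3)$ is therefore given locally by the equation $c^3u=\delta v$ in $X_1\times\PP^1$. Let $X_2$ be its normalization, and let $Z\subseteq X_2$ be the Cartier divisor $u=0$. It lies in the chart $v\neq0$, where it has the equation $u/v=\delta/c^3$. Over $U$ the map $X_2\arr X$ is an isomorphism and $Z$ is $V$.

The map $Z\arr S_1$ is finite. Every component of $Z$ has dimension $m-1$, so it dominates a component of $S_1$, and hence it meets $V$. Moreover $Z$ has no embedded points, being a Cartier divisor in a normal scheme. Since $V$ is integral, so is $Z$.

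The line bundle $\sO(Z)$ is the twist by $\sO(d)$ of the ideal generated by $\delta$ and $J^3$, so it is globally generated. Near $Z$ it is the pullback of $\sO(d)(-3D)$, so its restriction to $Z$ is ample. Let $X_2\arr Y$ be the Stein factorization of the morphism defined by $\sO(Z)$. Then $Y$ is normal and projective, and $Z$ is the preimage of an ample effective Cartier divisor of $Y$. The fibres over this divisor lie in $Z$, and so they are finite. By Zariski's main theorem, $X_2\arr Y$ is an isomorphism over a neighbourhood of this divisor. We take for $Y^\circ$ a small enough such neighbourhood.
\end{proof}

From now on $\widehat Y$ denotes the completion of $Y$ along $Z$, and $\iota\colon\widehat U\arr\widehat Y$ the open immersion. We call an affine open subset $\Spf A\subseteq\widehat Y$ \emph{small} if $\pi$ maps it into a standard chart $\A^n\subseteq\PP^n$ and $JA$ is generated by one element $c$. In this case
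\[
\Spf A\cap\widehat U=\Spf A\{1/c\},
\]
where $A\{1/c\}$ is the $\delta'$-adic completion of $A[1/c]$. Since $Z$ is integral and $c$ is not zero on it, $c$ is a non-zero divisor modulo every power of $\delta'$. Hence the map
\begin{equation}\label{injective}
A\arr A\{1/c\}
\end{equation}
is injective. In particular $A$ is reduced.

The next lemma is where transversality to the limit tangent spaces is used. It says that the singularities of $S$ are measured by $J$, whatever the degree of $H$.

\begin{lem}\label{minor}
Let $z\in Z$ be a closed point and let $\A^n$ be a standard chart containing $\pi(z)$. There are $f_1,\dots,f_h$ in the ideal of $X\cap\A^n$ and a maximal minor of the Jacobian matrix of $(f_1,\dots,f_h,\delta)$ which generates $J\sO_{Y,z}$.
\end{lem}
\begin{proof}
On $X\cap\A^n$ the ideal $J$ is generated by the coordinates of the forms $\omega=df_1\wedge\dots\wedge df_h$, where the $f_i$ run through the ideal of $X$. Choose $\omega$ so that one of its coordinates $c_0$ generates $J\sO_{Y,z}$. Then $\omega/c_0$ is regular and non-zero at $z$. At nearby points over $U$ it is a Pl\"ucker vector of the conormal space of $X$. Its value at $z$ is therefore a Pl\"ucker vector of the annihilator of a limit tangent space at $\pi(z)$. By \ref{transversal}(a), the form $(\omega/c_0)\wedge d\delta$ does not vanish at $z$. So one of the coordinates of $\omega\wedge d\delta$ is $c_0$ times a unit.
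\end{proof}

\begin{defn}
Let $\Spf A\subseteq\widehat Y$ be small. A \emph{good retraction} is a $k$-morphism $\rho\colon\Spf A\arr S$ whose composition with $S\subseteq X$ is congruent to $\pi$ modulo $c^2\delta'$.
\end{defn}

The ideal $(c^2\delta')$ does not depend on the choice of $c$ or of the chart. On $\Spf A\cap\widehat U$, a good retraction restricts to a retraction onto $V$.

\begin{lem}\label{existence}
Good retractions exist locally on $\widehat Y$.
\end{lem}
\begin{proof}
Fix a closed point $z\in Z$ and choose $f_1,\dots,f_h$ and a minor $c$ as in \ref{minor}. Let $t_1,\dots,t_{m-1}$ be the coordinates of $\A^n$ whose columns do not occur in this minor. Let $\Spf A$ be a small neighbourhood of $z$ with $JA=(c)$, and let $B$ be the coordinate ring of $X\cap\A^n$.

Embed $X\cap\A^n$ in $\A^{n+1}$ by means of an additional coordinate $y_0=\delta$. We apply \ref{taylor} to the equations $f_1,\dots,f_h,\delta-y_0$, with $y_0,t_1,\dots,t_{m-1}$ as the first $m$ coordinates. The relevant determinant is $c$ up to sign. We get a map
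\[
T\colon B\arr B[[w_0,\dots,w_{m-1}]],\qquad T(\delta)=\delta+c^2w_0 .
\]
Compose $T$ with the map to $A$ which is $\pi^*$ on $B$, sends $w_0$ to $-c\delta'$ and sends the other $w_i$ to $0$. This map is defined because $A$ is $\delta'$-adically complete. The composition $B\arr A$ sends $\delta$ to $\delta-c^3\delta'=0$, and it is congruent to $\pi^*$ modulo $c^2\delta'$. Since $A$ is reduced, it factors through the coordinate ring of $S\cap\A^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By \ref{algebraize} and \ref{model}, it is enough to extend $\widehat E_0$ to a coherent sheaf on $\widehat Y$. Let $\sM$ be the direct image of $E_0$ on $S$, which is coherent by \ref{finite}. For a good retraction $\rho$, the identification $\rho^*E_0=\widehat E_0$ of \ref{crystal} gives a map
\[
\rho^*\sM\arr\iota_*\widehat E_0
\]
on the domain of $\rho$. Let $\sL_\rho$ be its image. We will show that $\sL_\rho$ is coherent and does not depend on $\rho$. By \ref{existence}, the sheaves $\sL_\rho$ then glue to a coherent subsheaf of $\iota_*\widehat E_0$ whose restriction to $\widehat U$ is $\widehat E_0$.

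Both assertions are local. So we work on a small open subset $\Spf A$ on which $JA$ is generated by a minor $c$ as in \ref{minor}, with complementary coordinates $t_1,\dots,t_{m-1}$. Let $R$ be the coordinate ring of $S\cap\A^n$ and let $M=\Hl^0(\Spec R,\sM)$. Since $\rho^*(c)\equiv c$ modulo $c^2\delta'$, we have
\begin{equation}\label{unit}
\rho^*(c)\in c\cdot A^\times .
\end{equation}
In particular $c\neq0$ in $R$.

We check coherence. The minor $c$ belongs to $J$, so $\Spec R[1/c]\subseteq V$. By \eqref{unit} the module $(M\otimes_RA)[1/c]$ is then projective over $A[1/c]$. By \eqref{injective} it injects into its $\delta'$-adic completion, which is the module of sections of $\iota_*\widehat E_0$ over $\Spf A$. The same holds on every smaller affine open subset. Hence $\sL_\rho$ is the quotient of $\rho^*\sM$ by its $c$-power torsion, and it is coherent.

Now let $\rho'$ be a second good retraction on $\Spf A$. Apply \ref{taylor} to the domain $R$, with the equations $f_1,\dots,f_h,\delta$ and the coordinates $t_1,\dots,t_{m-1}$. We get $T\colon R\arr R[[w]]$ with $T(t_i)=t_i+c^2w_i$. The maps $\rho^*$ and $\rho'^*$ are congruent modulo $c^2\delta'$, so by \eqref{unit}
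\[
u_i=\frac{\rho'^*(t_i)-\rho^*(t_i)}{\rho^*(c)^2}\in\delta'A .
\]
Let $\ev\colon R[[w]]\arr A$ be the continuous extension of $\rho^*$ which sends $w_i$ to $u_i$. The maps $\ev\circ T$ and $\rho'^*$ agree on the $t_i$, and they agree modulo $\delta'$. Since $R[1/c]$ is \'etale over $k[t_1,\dots,t_{m-1}]$, they agree as maps to $A\{1/c\}$. By \eqref{injective} we conclude that
\[
\ev\circ T=\rho'^* .
\]

We use the notation of \ref{taylor sheaf} for the open subset $V\cap\A^n$ of $\Spec R$. For every $s$, the map $\ev$ defines a morphism $\gamma_s\colon\Spec\big(A\{1/c\}/(\delta'^s)\big)\arr V_s$ with $\pr\circ\gamma_s=\rho$ and $T\circ\gamma_s=\rho'$. Let $\mu\in M$, and pull back the formula of \ref{taylor sheaf} along the $\gamma_s$. By \ref{crystal} we obtain the equality
\[
\rho'^*\mu=\sum_j\ev(g_j)\,\rho^*\mu_j
\]
of sections of $\widehat E_0$ over $\Spf A\cap\widehat U$. The coefficients $\ev(g_j)$ lie in $A$. Therefore $\sL_{\rho'}\subseteq\sL_\rho$, and equality follows by symmetry.
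\end{proof}

\begin{proof}[Proof of Corollary \ref{corI}]
By \ref{bertini} both $U$ and $V$ are geometrically connected. The equivalence of Theorem \ref{thmI} is $k$-linear and monoidal, so it identifies the two $F$-divided fundamental gerbes. It also identifies the essentially finite objects, and so, by \ref{TZ}, the \'etale Nori gerbes. Applying this over $\overline k$ we get $\pi_1^\et(V_{\overline k})\simeq\pi_1^\et(U_{\overline k})$. The statement over $k$ follows from the homotopy exact sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corII}]
We prove the statement for any smooth open subset $U'\subseteq X$ whose complement has codimension at least two, by induction on $m=\dim X\geq2$. For $m=2$ we take $S=X$.

Let $m\geq3$ and let $U$ be the smooth locus. Since $k$ is infinite, there is a transversal hypersurface $H$ of degree greater than $3e$ which contains no component of $X\setminus U'$. Then $X'=(X\cap H)_\red$ is a variety, and $U'\cap H$ is a smooth open subset of $X'$ whose complement has codimension at least two. By \ref{locally free}(2) and Theorem \ref{thmI}, the restrictions give equivalences
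\[
\Fdiv(U'/k)\simeq\Fdiv(U/k)\simeq\Fdiv((U\cap H)/k)\simeq\Fdiv(((U'\cap H))/k).
\]
The same holds for $\pi_1^\et$ by Corollary \ref{corI} and the purity of the branch locus. We conclude by applying the inductive hypothesis to $X'$ and $U'\cap H$.
\end{proof}

\begin{ex}
Let $k$ be algebraically closed and let $G$ be a finite group, of order possibly divisible by $p$. Suppose that $G$ acts on $\PP^m$, with $m\geq3$, freely outside a closed subset of codimension at least two. Set $X=\PP^m/G$ and choose a projective embedding. All $F$-divided sheaves on $\PP^m$ are trivial (see \cite{Gie}). By \ref{locally free}(2) and \'etale descent we get $\Fdiv(U/k)\simeq\Rep_k(G)$. For a general hypersurface $H$ of large degree, Theorem \ref{thmI} then shows that $\pi_1^\et(U\cap H)=G$ and that all $F$-divided sheaves on $U\cap H$ are essentially finite. We did not need any information on the singularities of the invariant hypersurface in $\PP^m$ lying over $X\cap H$.
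\end{ex}

\section{The generic hyperplane}

For the generic hyperplane no blow-up is needed. One can retract the formal neighbourhood onto the section by moving the hyperplane. Such a retraction is not linear over the ground field, but this is harmless for \'etale covers.

\begin{proof}[Proof of Theorem \ref{thmII}]
We may assume that $k$ is algebraically closed. Purely inseparable field extensions do not affect \'etale covers, so we may replace $K$ by the separable closure of $k(a_0,\dots,a_n)$. By \ref{bertini} the hyperplane $H$ is transversal to $X_K$. Set $V=U_K\cap H$ and let $\widehat U$ be the completion of $U_K$ along $V$. Finite \'etale covers of $V$, and maps between them, lift uniquely to $\widehat U$. Together with \ref{lef}, this shows that the restriction of covers from $U_K$ to $V$ is fully faithful.

Let $X'$ be the normalization of $X$, let $Y=X'_K$, and let $Z\subseteq Y$ be the pullback of $H$. It is an ample Cartier divisor. It contains $V$ as an open subset whose complement has codimension at least two. We claim that the completion $\widehat Y$ of $Y$ along $Z$ locally retracts onto $Z$.

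Let $\Spec C\subseteq X'$ be the preimage of the chart $x_i\neq0$, set $\delta=\sum_ja_jx_j/x_i$, and let $A$ be the $\delta$-adic completion of $C\otimes_kK$. Consider the map
\[
k[a_0,\dots,a_n]\arr A,\qquad a_i\mapsto a_i-\delta,\qquad a_j\mapsto a_j\ \text{ for } j\neq i .
\]
It is congruent to the inclusion modulo $\delta$. Hence it extends to $k(a_0,\dots,a_n)$, and then to $K$ by Hensel's lemma, in such a way that the congruence is preserved. The induced map of $C$-algebras $C\otimes_kK\arr A$ sends $\delta$ to $0$ and is congruent to the canonical map modulo $\delta$. It defines a retraction $\rho\colon\Spf A\arr Z$, as claimed.

Let $V'\arr V$ be a finite \'etale cover and let $\sA$ be the sheaf of algebras of its lift to $\widehat U$. Write $j\colon V\arr Z$ for the inclusion, and set $\sL_s=j_*(\sA/\delta^s\sA)$. The sheaf $\sL_1$ is coherent by \ref{finite}. On $\Spf A\cap\widehat U$ the cover $\rho^*V'$ is a lift of $V'$, so it is the cover defined by $\sA$. Pulling back along $\rho$ thus shows that every local section of $\sL_1$ lifts to $\sL_s$, for all $s$. Hence, on $\Spf A$, the sequences
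\[
0\arr\sL_s\xrightarrow{\ \delta\ }\sL_{s+1}\arr\sL_1\arr0
\]
are exact. By induction the $\sL_s$ are coherent, and $\sL_{s+1}\arr\sL_s$ is surjective with kernel $\delta^s\sL_{s+1}$. So $(\sL_s)_s$ is a coherent sheaf on $\widehat Y$ which extends $\sA$.

By \ref{algebraize}, $\sA$ is the completion of a reflexive sheaf on $U_K$. By \ref{lef} its unit and its multiplication are algebraic as well. We obtain a finite algebra which is \'etale over an open neighbourhood $W$ of $V$ and restricts to $V'$. By \ref{bertini} the complement of $W$ in $U_K$ contains no divisor. By the purity of the branch locus, the cover extends from $W$ to $U_K$.
\end{proof}

\begin{rmk}
Let $k$ be algebraically closed and let $X$ be defined over a subfield $k_0$. Theorem \ref{thmII} applies to every hyperplane over $k$ whose coefficients $a_0,\dots,a_n$ are algebraically independent over $k_0$. Indeed, after enlarging $k_0$ we may assume that they form a transcendence basis of $k$ over $k_0$. In particular, if $k$ is uncountable, the theorem holds for a very general hyperplane.
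\end{rmk}

\appendix

\section{Transversal Hypersurfaces}

\begin{proof}[Proof of Lemma \ref{bertini}]
We may assume that $k$ is algebraically closed. The pairs $(x,T)$, where $T$ is a limit tangent space at $x$, form a projective variety of dimension $m$. For a fixed pair, the conditions $\delta(x)=0$ and $d\delta|_T=0$ are $m+1$ independent linear conditions on forms of degree $d\geq1$. Hence the hypersurfaces violating (a) form a proper closed subset. Condition (b) says that $H$ contains none of finitely many non-empty closed subsets, so it is also a dense open condition.

Let $H$ be transversal. By (a), $H$ does not contain $X$ and $V$ is smooth. Every component of $X\setminus U$ is the image of a component of the exceptional divisor, so by (b) it is not contained in $H$. Therefore
\[
\dim(S\setminus V)\leq m-3 .
\]
Since $S$ has pure dimension $m-1$, the open subset $V$ is dense and its complement has codimension at least two. By Grothendieck's connectedness theorem \cite[Expos\'e XIII, \S2]{SGA2}, a hypersurface section of an irreducible projective variety of dimension $m\geq 2$ remains connected after removing a closed subset of dimension less than $m-2$. So $V$ is connected, hence integral, and $S$ is a variety.

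Finally, the closure of a prime divisor of $U$ meets $H$ in a set of dimension at least $m-2$. This set cannot lie in $S\setminus V$, so the divisor meets $V$.
\end{proof}

\section{Formal Sections}

Statements close to \ref{lef} can be found in \cite[Expos\'e XII]{SGA2} and in \cite{ES} and its appendix. We include a short proof.

\begin{proof}[Proof of Proposition \ref{lef}]
Dualizing a presentation of $\sE^\vee$, we write $\sE$ as the kernel of a map between finite sums of sheaves $\sO_U(j)$. Completion is exact, so it suffices to treat $\sE=\sO_U(j)$. Consider the graded rings
\[
P=\bigoplus_{j\in\Z}\Hl^0(U,\sO(j)),\qquad P'=\bigoplus_{j\in\Z}\Hl^0(\widehat U,\sO(j)),\qquad B=\bigoplus_{j\in\Z}\Hl^0(V,\sO(j)).
\]
The complements of $U$ in $X$ and of $V$ in $S$ have codimension at least two. Hence $P$ and $B$ are the section rings of the normalizations of $X$ and of $S$. In particular they are normal Noetherian domains and $B$ is finite over $P$. We have inclusions
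\[
P\subseteq P',\qquad P/\delta P\subseteq P'/\delta P'\subseteq B .
\]
The rings $P/\delta P$ and $B$ have the same fraction field, namely that of the homogeneous coordinate ring of $S$.

A non-zero homogeneous element of $P'$ is divisible by only finitely many powers of $\delta$. Since $B$ vanishes in negative degrees, so does $P'$. By the graded Nakayama lemma $P'$ is finite over $P$. Moreover $P'$ is a domain, because $\delta$ is a non-zero divisor of positive degree and $P'/\delta P'$ is a domain.

The ideal $\pp=\delta P$ is prime, and $P_\pp$ is a discrete valuation ring with uniformizer $\delta$. The module $P'_\pp$ is finite and free over it. Its reduction modulo $\delta$ is contained in $B_\pp$, which is the residue field of $P_\pp$. So $P'$ has rank one over $P$. Since $P$ is normal, $P'=P$.

The last assertion of the proposition follows because the sheaf of homomorphisms between two reflexive sheaves is reflexive and its formation commutes with completion.
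\end{proof}

\end{document}
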